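\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CP}{\mathcal P}
\newcommand{\CV}{\mathcal V}
\newcommand{\bd}{\partial}
\newcommand{\NC}{\mathsf{NC}^0}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\QNC}{\mathsf{QNC}^0}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

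\title[Locally checkable quantum advantage]{Locally checkable quantum
advantage over circuits with modular gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we construct a search problem that a constant-depth
quantum circuit with bounded fan-in solves with certainty, and whose
solutions are verified by a CNF formula of constant width. Classical
circuits of constant depth $D$ and size $\exp(n^{c/D})$, with unbounded
fan-in AND, OR and $\mathrm{MOD}_p$ gates, solve it with probability at
most $\exp(-n^{c/D})$. Thus an unconditional quantum advantage over
$\AC[p]$ can be certified by tests that each read a bounded number of bits.
The quantum circuit comes from the Cartan formula for Steenrod operations.
\end{abstract}

\maketitle

This paper belongs to the study of quantum advantage in constant depth,
where separations can be proved without complexity assumptions. Informally
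(the definitions are in Section~1), a search problem is in $\QNC$ if a
constant-depth quantum circuit with gates of bounded fan-in finds a valid
output for every input. Bravyi, Gosset and K\"onig~\cite{BGK} found such a
problem outside $\NC$. Bene Watts, Kothari, Schaeffer and Tal~\cite{WKST}
extended the lower bound to $\AC$ and asked whether it could be extended to
$\AC[p]$. This was first achieved with quantum advice~\cite{WKST,GK} or
with interaction~\cite{GS}, and recently without either, by de Oliveira and
Hsieh~\cite{dOH} and in~\cite{Front}.

These results leave open how little power is needed to \emph{verify} the
advantage. To test an answer to the problems of~\cite{BGK,WKST} one must
compute the parity of a long string, so the verifier is stronger than the
classical circuits that are being ruled out. In~\cite{Front} the verifier
is brought down to $\AC[p]$. To our knowledge, no separation of $\QNC$ even
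from $\AC$ was known with a verifier in $\AC$. The strongest natural
requirement is that the problem be \emph{locally checkable}: an answer is
valid when it passes a list of tests, each of bounded size. The usual way
to make a parity check local is to ask for the partial sums as well, but a
$\QNC$ circuit cannot supply them. Local checkability is a central notion
of distributed computing~\cite{NS}, and quantum advantages for such
problems are known there~\cite{Bal,FLS}. The lower bounds in that setting
limit the distance that information can travel, which is no limitation for
a circuit with arbitrary wiring.

We show that for every prime $p$ there is a locally checkable problem that
is solved in $\QNC$ with probability one, while $\AC[p]$ circuits of
exponential size solve it with only exponentially small probability. So the
$\AC[p]$ verifier can be replaced by a conjunction of clauses of constant
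width. The problem and the finite quantum gate set both depend on $p$; we
do not obtain one problem that works for all primes.

The argument has a combinatorial half and a topological half, and we keep
them apart. Everything that is needed from topology is collected in
Lemma~\ref{technical}, whose statement mentions only local systems of
linear equations. In Section~2 we state this lemma and derive the main
result (Theorem~\ref{main}) from it by the polynomial method.

Lemma~\ref{technical} is proved in Section~3. The equations ask one to
divide a cohomology class of a torus by another class. Classically this
cannot be done by a local rule, because the corresponding universal classes
do not divide each other. A quantum circuit needs only a weaker relation
between the universal classes, and the Steenrod operations provide it. The
local form of Poincar\'e duality that is used along the way is verified in
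Section~4.

\section{Notation and preliminaries}

{\bf A prime $p$ is fixed throughout. We put $d=4p$, $K=\F_{p^2}$ and
$q=p^2-1$. Unless we say otherwise, constants, including those implied by
$O(\cdot)$, depend only on $p$.} The size of the problem is governed by an
integer $L$, which is always assumed to be sufficiently large.

\subsection{Circuits and relations}

An \emph{$\AC[p]$ circuit} is built from NOT gates and from AND, OR and
$\mathrm{MOD}_p$ gates of unbounded fan-in. It may have many outputs, and
its size is the number of gates. A \emph{$\QNC$ circuit} is a quantum
circuit of constant depth with gates of bounded fan-in. It starts from the
input string and ancillas in the state $|0\rangle$, and it ends with a
measurement in the standard basis.

\begin{definition}
A family of relations $R_n\subseteq\{0,1\}^n\times\{0,1\}^{O(n)}$ is
\emph{locally checkable} if each $R_n$ is defined by a CNF formula in which
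every clause has $O(1)$ literals and every variable occurs in $O(1)$
clauses.
\end{definition}

Apart from their closure under composition, we use only the following
property of $\AC[p]$ circuits.

\begin{fact}\cite{Raz,Smo}\label{RS}
Let $C$ be an $\AC[p]$ circuit of size $S$ and depth $D$, and let
$0<\varepsilon<1/2$. For every distribution on the inputs there are
polynomials over $\F_p$ of degree at most $(O(\log(S/\varepsilon)))^D$, one
for each output bit, that with probability at least $1-\varepsilon$ agree
with all the outputs of $C$ simultaneously.
\end{fact}

\subsection{Local quantum circuits}

Put
$$
N=3(d+1)L,\qquad T=(\Z/3N\Z)^d,\qquad Q_r=\{-r,\dots,r\}^d.
$$
The elements of $T$ are called \emph{sites}. Distance in $T$ is measured in
the supremum norm, so that $v+Q_r$ is the ball of radius $r$ about $v$. The
distance to the empty set is infinite.

\begin{definition}
Let $\Sigma$ and $V$ be finite sets that do not depend on $L$. A
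\emph{local quantum circuit} takes a classical input $u\in\Sigma^T$ and
produces a random output $y\in V^T$ as follows.
\begin{enumerate}
\item Every site carries a register of dimension $O(1)$, initially in a
fixed basis state.
\item Then $O(1)$ layers are applied. A layer is given by a family of
disjoint balls of radius $O(1)$. On the registers of each ball it applies a
unitary, which may depend on the ball and on the restriction of $u$ to the
ball, and which comes from a finite list independent of $L$.
\item Every register is measured in the standard basis, and $y(v)$ is a
fixed function of the outcome at $v$.
\end{enumerate}
\end{definition}

A family of commuting gates of bounded radius, $O(1)$ for each site, can be
arranged in $O(1)$ layers by greedy colouring. We also use two standard
observations.

\begin{fact}\label{cone}
For a local quantum circuit the following hold.
\begin{enumerate}
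\item For every constant $r$ there is a constant $r'$ such that the law of
$y\restriction(v+Q_r)$ depends only on $u\restriction(v+Q_{r'})$.
\item If letters and registers are encoded by $O(1)$ bits and qubits each,
the circuit becomes a $\QNC$ circuit on $O(|T|)$ qubits, with gates from a
finite set independent of $L$.
\end{enumerate}
\end{fact}

For (1), the gates outside the backward light cone of $v+Q_r$ do not affect
the reduced state of that ball. For (2), a unitary chosen according to
$O(1)$ input bits is a single controlled gate on $O(1)$ qubits.

\subsection{Cochains}

This subsection is needed only in Sections~3 and~4. Chains and cochains of
simplicial sets are normalized, and have coefficients in $K$ unless others
are indicated. The cup product is written by juxtaposition. The cap product
is determined by $\langle\eta',c\cap\eta\rangle=\langle\eta\eta',c\rangle$.
For a cochain $\eta$ of degree $j$ it satisfies
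\begin{equation}\label{cap}
(c\cap\eta)\cap\eta'=c\cap(\eta\eta'),\qquad
\bd(c\cap\eta)=(-1)^j(\bd c\cap\eta-c\cap\delta\eta).
\end{equation}

We triangulate $\R^d$ by the hyperplanes $s_i=k$ and $s_i-s_j=k$ for
$k\in\Z$. The simplices are the chains $v_0<\dots<v_j$ in the
coordinatewise order of $\Z^d$ for which $v_j-v_0\in\{0,1\}^d$. We say that
such a simplex is \emph{based at} $v_0$. The quotient by $3N\Z^d$ is a
triangulated torus $M$ with vertex set $T$. Its fundamental cycle is
denoted by $[M]$.

\begin{fact}\cite[\S\S23--24]{May}\label{models}
Let $A$ be an abelian group and $j\ge1$. The simplicial set whose
$k$-simplices are the elements of $C^j(\Delta^k;A)$ is contractible. The
simplicial set $BA$ whose $k$-simplices are the elements of
$Z^1(\Delta^k;A)$ is a $K(A,1)$. Simplicial maps from $X$ to these two
simplicial sets correspond, by pulling back the tautological cochain, to
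elements of $C^j(X;A)$ and of $Z^1(X;A)$ respectively.
\end{fact}

We write $\CP^i$ for the Steenrod reduced powers when $p$ is odd, and put
$\CP^i=\mathrm{Sq}^{2i}$ when $p=2$. They are extended $K$-linearly to
$H^*(X;K)=H^*(X;\F_p)\otimes K$. We use the Cartan formula, the vanishing
of $\mathrm{Sq}^1$ on reductions of integral classes, and the following
rules for $c\in H^2(X;\F_p)$: we have $\CP^1c=c^p$ and $\CP^2c=0$, and if
$p=2$ then $\mathrm{Sq}^ic=0$ for $i>2$. See \cite[Section~4.L]{Hat}.

\section{Main result}

We can now state the theorem.

\begin{theorem}\label{main}
Let $p$ be a prime. There is a constant $c>0$, and there are relations
$R_n$ and distributions $\CD_n$ on $\{0,1\}^n$, defined for infinitely many
$n$, such that:
\begin{enumerate}
\item the family $R_n$ is locally checkable;
\item a $\QNC$ circuit on $O(n)$ qubits, with gates from a fixed finite
set, outputs for every $x\in\{0,1\}^n$ a string $Y$ with $(x,Y)\in R_n$,
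with probability one;
\item for every $D\ge1$ and all sufficiently large $n$, every $\AC[p]$
circuit $C$ of depth $D$ and size at most $\exp(n^{c/D})$ satisfies
$$
\Pr_{x\sim\CD_n}\bigl[(x,C(x))\in R_n\bigr]\le\exp(-n^{c/D}).
$$
\end{enumerate}
\end{theorem}

By averaging, (3) also holds for circuits that use random bits or random
advice. The input lengths are $n=\Theta(L^d)$, and both the tests and the
quantum gates are geometrically local on a torus of dimension $d=4p$.

The proof starts from a much weaker advantage, described in
Lemma~\ref{technical}. The lemma gives a local system of linear equations
that a quantum circuit can solve, together with a bounded number of
parameters, each of which affects the equations in its own region. It says
that solutions cannot be chosen so that each parameter influences them only
within distance $L$ of its region. This is no obstacle for a circuit, which
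can read all the parameters at once. We will therefore lay out copies of
the system for all values of the parameters, and permute the copies
gradually as one moves away from each region. To tell which copy is which
at distance $L$, a circuit would have to multiply $L$ elements of $K^*$.

\begin{lemma}\label{technical}
There are finite sets $\Sigma$ and $W$, a finite-dimensional $K$-vector
space $V$, an integer $r$, and affine subspaces
$A(\bar u)\subseteq V^{Q_r}$ for $\bar u\in\Sigma^{Q_r}$, all independent
of $L$, with the following properties. Put $\Gamma=(K^*)^W$, and call
$y\in V^T$ a \emph{solution} for $u\in\Sigma^T$ if
$$
(y(v+e))_{e\in Q_r}\in A\bigl((u(v+e))_{e\in Q_r}\bigr)
\quad\text{for all }v\in T.
$$
Then for every large $L$ there are sets $U_w\subseteq T$ $(w\in W)$ and
inputs $u^\theta\in\Sigma^T$ $(\theta\in\Gamma)$ such that:
\begin{enumerate}
\item some local quantum circuit, with gates of radius at most $r$, outputs
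a solution for every $u\in\Sigma^T$ with probability one;
\item $u^\theta(v)$ depends only on those coordinates $\theta_w$ for which
$v\in U_w$;
\item there is no family $(y^\theta)_{\theta\in\Gamma}$ in which
$y^\theta$ is a solution for $u^\theta$ and $y^\theta(v)$ depends only on
those coordinates $\theta_w$ for which $\dist(v,U_w)<L$.
\end{enumerate}
\end{lemma}

The proof is postponed to Section~3. For the rest of this section we fix
the objects that the lemma provides.

\begin{notation}
An \emph{instance} is a function $x:T\times Q_r\to\Gamma$, and an
\emph{answer} is a function $Y:T\times\Gamma\to V$. The answer
\emph{passes at $v$} if, for every $\theta\in\Gamma$,
$$
\bigl(Y(v+e,\theta x(v,e))\bigr)_{e\in Q_r}\in
A\Bigl(\bigl(u^{\theta x(v,e)}(v+e)\bigr)_{e\in Q_r}\Bigr).
$$
For $\gamma:T\to\Gamma$, let $x^\gamma$ be the instance
$x^\gamma(v,e)=\gamma(v+e)\gamma(v)^{-1}$.
\end{notation}

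The instance $x^\gamma$ divides $T\times\Gamma$ into the \emph{sheets}
$\{(v,\eta\gamma(v)):v\in T\}$, where $\eta\in\Gamma$. Substituting
$\theta=\eta\gamma(v)$, we see that $Y$ passes at every site for $x^\gamma$
if and only if, for every $\eta\in\Gamma$,
\begin{equation}\label{sheet}
v\mapsto Y(v,\eta\gamma(v))\quad\text{is a solution for}\quad
v\mapsto u^{\eta\gamma(v)}(v).
\end{equation}

We lift the circuit of Lemma~\ref{technical}(1) to instances. The site $v$
now carries one copy $(v,\theta)$ of the old register for each
$\theta\in\Gamma$. An old gate centred at $v$ is replaced by $|\Gamma|$
gates. The gate with index $\theta$ uses the register $(v+e,\theta x(v,e))$
in place of the register at $v+e$, and the letter $u^{\theta x(v,e)}(v+e)$
in place of $u(v+e)$. Different values of $\theta$ use disjoint registers,
so the result is a local quantum circuit with input $x$ and output $Y$. On
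the instance $x^\gamma$ it runs the old circuit separately on each sheet.
By \eqref{sheet}, its answer then passes at every site with probability
one.

Let $r'$ be the constant that Fact~\ref{cone}(1) associates with $r$ and
the lifted circuit.

\begin{definition}\label{relation}
An instance $x$ is \emph{flat at $v$} if it agrees with some $x^\gamma$ on
$(v+Q_{r'})\times Q_r$. An answer $Y$ is \emph{valid} for $x$ if it passes
at every site at which $x$ is flat.

We encode each value $x(v,e)$ and $Y(v,\theta)$ by a block of $O(1)$ bits,
and read unused blocks as a fixed default letter. Then instances have
length $n=\Theta(L^d)$, and $R_n$ is the relation ``$Y$ is valid for $x$''.
\end{definition}

\begin{lemma}\label{upper}
The relations $R_n$ satisfy parts {\rm(1)} and {\rm(2)} of
Theorem~\ref{main}.
\end{lemma}

\begin{proof}
The condition at $v$ involves only the $O(1)$ bits stored within bounded
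distance of $v$. Writing each of these conditions as a CNF formula gives
(1).

Suppose that $x$ agrees with $x^\gamma$ on $(v+Q_{r'})\times Q_r$. The test
at $v$ is then the same for the two instances. By the choice of $r'$, so is
the law of the part of the answer that the test reads. Hence the answer of
the lifted circuit on $x$ passes at $v$ with probability one. Now (2)
follows from Fact~\ref{cone}(2).
\end{proof}

We turn to the hard distribution.

\begin{notation}
Let $Z=(K^*)^{W\times\{1,\dots,L\}}$. We write $z\in Z$ as a tuple of
\emph{blocks} $z_w=(z_{w,1},\dots,z_{w,L})$. Define $h(z)\in\Gamma$ and
$\gamma_z:T\to\Gamma$ by
$$
h(z)_w=\prod_{t=1}^Lz_{w,t},\qquad
\gamma_z(v)_w=\prod_{\dist(v,U_w)<t\le L}z_{w,t}.
$$
Put $x^z=x^{\gamma_z}$, and let $\CD_n$ be the law of $x^z$ for a uniformly
random $z\in Z$.
\end{notation}

The maps $z\mapsto h(z)$, $z\mapsto\gamma_z$ and $z\mapsto x^z$ are group
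homomorphisms. If $v\in U_w$, then $\gamma_z(v)_w=h(z)_w$. So
Lemma~\ref{technical}(2) gives $u^{\eta\gamma_z(v)}(v)=u^{\eta h(z)}(v)$.
By \eqref{sheet}, an answer $Y$ is valid for $x^z$ if and only if, for
every $\eta\in\Gamma$,
\begin{equation}\label{hard}
v\mapsto Y(v,\eta\gamma_z(v))\quad\text{is a solution for}\quad
u^{\eta h(z)}.
\end{equation}
Also, since $\dist(\cdot,U_w)$ is $1$-Lipschitz, each value $x^z(v,e)$
depends on at most $r|W|$ of the variables $z_{w,t}$.

The monomials $z^m$ with $m\in(\Z/q\Z)^{W\times\{1,\dots,L\}}$ are the
characters of $Z$, and they form a basis of the space of functions
$Z\to K$. The \emph{weight} of $z^m$ is the number of nonzero entries of
$m$. A function $Z\to V$ has weight at most $k$ if each of its coordinates
is a linear combination of monomials of weight at most $k$.

The lower bound now takes two steps.
\begin{itemize}
\item Functions of small weight cannot produce valid answers for nearly all
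$z$ (Lemma~\ref{lowweight}).
\item A circuit that succeeds for a small fraction of $z$ can be turned
into one that succeeds for every $z$ (Lemma~\ref{amplify}).
\end{itemize}
In the first step we remove the errors by multiplying by a polynomial that
vanishes on them. This device comes from the polynomial
method~\cite{Smo,ABFR,KS}. We then average the answers with coefficients in
$K$, which is legitimate because the equations are affine over $K$.

\begin{lemma}\label{lowweight}
There are constants $c_1,\varepsilon>0$ such that the following holds for
all large $L$. Let $(Y_z)_{z\in Z}$ be a family of answers such that each
function $z\mapsto Y_z(v,\theta)$ has weight at most $c_1\sqrt L$. Then
$Y_z$ is invalid for $x^z$ for more than $\varepsilon|Z|$ values of $z$.
\end{lemma}

\begin{proof}
For $m\in(\Z/q\Z)^L$ and $j\in\Z/q\Z$, let $n_j(m)$ be the number of
entries of $m$ that are equal to $j$. Put
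\begin{align*}
E&=\{m: n_0(m)>n_j(m)\text{ for all }j\ne0\},\\
E_0&=\{m: n_0(m)>n_j(m)+2c_1\sqrt L\text{ for all }j\ne0\}.
\end{align*}
If $m$ is uniformly random and $i\neq j$, then $(n_i-n_j)/\sqrt L$
converges in law to a nondegenerate Gaussian. We can therefore fix $c_1>0$
so small that, for large $L$, with probability at least $1/2$ any two of
the numbers $n_j$ differ by more than $2c_1\sqrt L$. By symmetry,
$|E_0|\ge q^L/(2q)$. Put $\varepsilon=\frac12(2q)^{-|W|}$.

Let $\CV$ be the space of functions on $(K^*)^L$ spanned by the monomials
$s^m$ with $m\in E$.

\begin{claim}\label{weights}
For every $s^*\in(K^*)^L$ and $a\in K^*$ there is a function
$\nu:(K^*)^L\to K$, supported on $\{s:\prod_ts_t=a\}$, such that
$$
\sum_s\nu(s)f(s)=f(s^*)\quad\text{for all }f\in\CV.
$$
\end{claim}

\begin{proof}
Two monomials $s^m$ and $s^{m'}$ agree on the subgroup
$\{s:\prod_ts_t=1\}$ only if $m-m'$ is a constant vector. Adding a nonzero
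constant vector changes the most frequent entry. So the monomials with
$m\in E$ restrict to distinct characters of this subgroup, and they are
linearly independent on each of its cosets. Hence every linear functional
on $\CV$ is a linear combination of evaluations at points of any given
coset. We apply this to evaluation at $s^*$.
\end{proof}

Suppose that $Y_z$ is invalid for at most $\varepsilon|Z|$ values of $z$.
There are at least $2\varepsilon|Z|$ monomials $z^m$ such that every block
$m_w$ lies in $E_0$. So some nonzero linear combination $\chi$ of them
vanishes at every $z$ for which $Y_z$ is invalid. Choose $z^*$ with
$\chi(z^*)\ne0$, and rescale $\chi$ so that $\chi(z^*)=1$.

Changing at most $c_1\sqrt L$ entries of an element of $E_0$ gives an
element of $E$. Consequently:
\begin{itemize}
\item[($*$)] if all blocks other than $z_w$ are fixed, then $\chi(z)$ and
every coordinate of $\chi(z)Y_z(v,\theta)$, for any fixed $(v,\theta)$,
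belong to $\CV$ as functions of $z_w$.
\end{itemize}
Let $\nu_{w,a}$ be the function that Claim~\ref{weights} gives for $z^*_w$
and $a$. For $\theta\in\Gamma$ put
$\nu_\theta(z)=\prod_w\nu_{w,\theta_w}(z_w)$ and
\begin{equation}\label{average}
y^\theta(v)=\sum_{z\in Z}\nu_\theta(z)\chi(z)\,Y_z(v,\gamma_z(v)).
\end{equation}

We first check that $y^\theta$ is a solution for $u^\theta$. Summing over
one block at a time and using ($*$), we get
$\sum_z\nu_\theta(z)\chi(z)=\chi(z^*)=1$. If $\nu_\theta(z)\chi(z)\ne0$,
then $h(z)=\theta$ and $Y_z$ is valid. For such $z$, \eqref{hard} with
$\eta=1$ says that $v\mapsto Y_z(v,\gamma_z(v))$ is a solution for
$u^\theta$. Thus $y^\theta$ is an affine combination of solutions for
$u^\theta$, and so it is a solution.

Now let $\dist(v,U_w)\ge L$. Then $\gamma_z(v)$ does not depend on $z_w$.
Fix the other blocks in \eqref{average}. By ($*$), the sum over $z_w$
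against $\nu_{w,\theta_w}$ has the effect of substituting $z^*_w$ for $z_w$
in $\chi(z)Y_z(v,\gamma_z(v))$, whatever the value of $\theta_w$. Hence
$y^\theta(v)$ does not depend on $\theta_w$. This contradicts
Lemma~\ref{technical}(3).
\end{proof}

The second step uses the random self-reducibility of iterated products, as
in~\cite{Kil,GS}. It also uses the fact that the classical circuit is able
to run the verifier.

\begin{lemma}\label{amplify}
There is a constant $D_0$ with the following property. If an $\AC[p]$
circuit $C$ of size $S$ and depth $D$ gives a valid answer with probability
$\rho>0$ under $\CD_n$, then some $\AC[p]$ circuit of size
$O(n(S+n)/\rho)$ and depth at most $D+D_0$ gives a valid answer for every
$x^z$.
\end{lemma}

\begin{proof}
Fix $z'\in Z$. If $Y$ is valid for $x^{zz'}$, then
$$
Y'(v,\theta)=Y\bigl(v,\theta\gamma_{z'}(v)h(z')^{-1}\bigr)
$$
is valid for $x^z$. Indeed, given $\eta$, put $\eta'=\eta h(z')^{-1}$. Then
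$Y'(v,\eta\gamma_z(v))=Y(v,\eta'\gamma_{zz'}(v))$ and
$\eta'h(zz')=\eta h(z)$, so \eqref{hard} applies. The passage from $x^z$ to
$x^{zz'}=x^zx^{z'}$ acts on each block of $O(1)$ bits separately, and the
passage from $Y$ to $Y'$ only permutes wires. We obtain a circuit $C_{z'}$
of size $S+O(n)$ and depth $D+O(1)$ that succeeds on $x^z$ whenever $C$
succeeds on $x^{zz'}$.

Choose $k=\lceil(1+\ln|Z|)/\rho\rceil=O(n/\rho)$ elements $z'$
independently and uniformly. For a given $z$, the probability that all the
circuits $C_{z'}$ fail on $x^z$ is at most $(1-\rho)^k<1/|Z|$. So there is
a choice for which every $x^z$ is solved by at least one of them. Run these
$k$ circuits in parallel, evaluate the CNF formula for $R_n$ on each
answer, and output the first valid answer. This adds $O(kn)$ gates and
$O(1)$ layers.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{main}]
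Parts (1) and (2) are Lemma~\ref{upper}. For (3), choose $c>0$ with
$c(1+D_0)<1/(2d)$. Suppose that a circuit of depth $D$ and size at most
$\exp(n^{c/D})$ succeeds with probability greater than $\exp(-n^{c/D})$,
where $n$ is large in terms of $D$. Lemma~\ref{amplify} gives a circuit of
depth at most $D+D_0$ and size $\exp(O(n^{c/D}))$ that succeeds on every
$x^z$.

Apply Fact~\ref{RS} to this circuit and to $\CD_n$, with the constant
$\varepsilon$ of Lemma~\ref{lowweight}. The coordinates of $Y(v,\theta)$
are polynomials of bounded degree over $K$ in the output bits, and each
input bit depends on $O(1)$ of the variables $z_{w,t}$. Composing, we
obtain answers $Y_z$ that are valid for all but at most $\varepsilon|Z|$
values of $z$, and that have weight at most
$$
\bigl(O(n^{c/D})\bigr)^{D+D_0}=o(n^{1/(2d)})=o(\sqrt L).
$$
This contradicts Lemma~\ref{lowweight}.
\end{proof}

\section{Proof of Lemma~\ref{technical}}

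In this section $G$ is the additive group $\F_p\times\F_p$, and $\zeta$ is
a fixed element of $K\setminus\F_p$. We write $\tr:K\to\F_p$ for the trace.

\subsection{A division problem}

Let $u=(u_1,u_2)\in Z^1(X;G)$ be a cocycle on a simplicial set $X$. Let
$\tilde u_i$ be the integer lift of $u_i$ with values in $\{0,\dots,p-1\}$.
Then $\delta\tilde u_i/p$ is an integral $2$-cocycle, and we denote its
reduction modulo $p$ by $b_i$. It represents the Bockstein of $u_i$. Put
$$
\ell=b_1+\zeta b_2\in Z^2(X),\qquad\omega=b_2^{2p}\in Z^d(X).
$$
These cocycles are natural in $(X,u)$. In particular, their value on a
simplex depends only on the restriction of $u$ to that simplex.

The problem to be solved is this: given $u\in Z^1(M;G)$, find
$\alpha\in C^{d-1}(M)$ and $\beta\in C^{d-2}(M)$ such that
\begin{equation}\label{division}
\delta\beta=0,\qquad\delta\alpha=\omega+\beta\ell.
\end{equation}
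The first part of the next lemma will rule out classical local solutions,
and the second part will give the quantum circuit.

\begin{lemma}\label{steenrod}
The cohomology classes of $\ell$ and $\omega$ have the following
properties.
\begin{enumerate}
\item For the tautological cocycle on $BG$, the class $\omega$ is not a
multiple of $\ell$ in $H^*(BG)$.
\item For any $(X,u)$ and any $\xi\in H^2(X)$, if $\ell\xi=0$ then
$\omega\xi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $p$ is odd, $H^*(BG)$ is the tensor product of $K[b_1,b_2]$ with an
exterior algebra. If $p=2$, it is $K[u_1,u_2]$, and $b_i=u_i^2$. In both
cases it is a free module over the polynomial ring $K[b_1,b_2]$, with a
basis that contains $1$. So it is enough to note that $b_1+\zeta b_2$ does
not divide $b_2^{2p}$ in $K[b_1,b_2]$.

(2) Put $\bar\ell=b_1+\zeta^pb_2$. Since $\zeta^{p^2}=\zeta$, we have
$$
\CP^1\ell=b_1^p+\zeta b_2^p=\bar\ell^{\,p}.
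$$
Also $\CP^2\ell=\CP^2\xi=0$, and $\mathrm{Sq}^1\ell=0$ if $p=2$. Applying
$\CP^1$ and $\CP^2$ to the equation $\ell\xi=0$, we get from the Cartan
formula
$$
\bar\ell^{\,p}\xi+\ell\,\CP^1\xi=0,\qquad\bar\ell^{\,p}\,\CP^1\xi=0.
$$
Multiplying the first equation by $\bar\ell^{\,p}$ and using the second
gives $\bar\ell^{\,2p}\xi=0$. But $\bar\ell=\ell+(\zeta^p-\zeta)b_2$ and
$\ell\xi=0$, so
$\bar\ell^{\,2p}\xi=(\zeta^p-\zeta)^{2p}\omega\xi$. Finally,
$\zeta^p\ne\zeta$.
\end{proof}

\subsection{A local phase function}

We use Lemma~\ref{steenrod}(2) to build a sum of local terms that
transforms in a prescribed way. Making constant-depth diagonal circuits out
of universal cochains is a familiar idea in the theory of
symmetry-protected phases~\cite{CGLW} and of logical gates~\cite{BDET,HKZ}.

\begin{proposition}\label{phase}
There is a function
$$
\Omega:Z^1(\Delta^d;G)\times C^1(\Delta^d)\times C^2(\Delta^d)\to K,
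$$
independent of $L$, with the following property. For $u\in Z^1(M;G)$,
$\varphi\in C^1(M)$ and $\psi\in C^2(M)$, let $\Omega(u,\varphi,\psi)$ be
the $d$-cochain obtained by applying $\Omega$ to the restrictions to each
$d$-simplex, and put
$\CI(u,\varphi,\psi)=\langle\Omega(u,\varphi,\psi),[M]\rangle$. Then
$$
\CI(u,\ \varphi+\delta\lambda,\ \psi+\delta\mu-\ell\lambda)
=\CI(u,\varphi,\psi)+\langle\omega\lambda,[M]\rangle
$$
for all $\lambda\in C^0(M)$ and $\mu\in C^1(M)$.
\end{proposition}

\begin{proof}
Let $\CE$ be the simplicial set whose $k$-simplices are the triples
$$
(u,\xi,\xi')\in Z^1(\Delta^k;G)\times Z^2(\Delta^k)\times C^3(\Delta^k)
\quad\text{with}\quad\delta\xi'=\ell\xi.
$$
A map $X\to\CE$ is the same thing as a triple of cochains on $X$ satisfying
these conditions. The tautological triple on $\CE$ satisfies them, so by
Lemma~\ref{steenrod}(2) there is $\Xi\in C^{d+1}(\CE)$ with
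$\delta\Xi=\omega\xi$.

Let $\CF$ be the simplicial set whose $k$-simplices are all triples
$$
(u,\varphi,\psi)\in Z^1(\Delta^k;G)\times C^1(\Delta^k)\times
C^2(\Delta^k).
$$
By Fact~\ref{models}, the projection $\pi:\CF\to BG$ induces an isomorphism
in cohomology. Define $f:\CF\to\CE$ by
$$
f(u,\varphi,\psi)=(u,\ \delta\varphi,\ \delta\psi+\ell\varphi).
$$
On $\CF$ we have $\delta f^*\Xi=\omega\,\delta\varphi=\delta(\omega\varphi)$.
So $\omega\varphi-f^*\Xi$ is a cocycle, and there are $\Omega\in C^d(\CF)$
and $\Xi_0\in Z^{d+1}(BG)$ such that
\begin{equation}\label{universal}
\omega\varphi-f^*\Xi=\delta\Omega+\pi^*\Xi_0.
\end{equation}
The cochain $\Omega$ is a function on the $d$-simplices of $\CF$. We show
that it has the required property.

Pull $u$, $\varphi$ and $\psi$ back from $M$ to $M\times\Delta^1$, keeping
their names. Choose cochains $\hat\lambda$ and $\hat\mu$ on
$M\times\Delta^1$ that vanish on $M\times\{0\}$ and restrict to $\lambda$
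and $\mu$ on $M\times\{1\}$. Put
$$
\hat\varphi=\varphi+\delta\hat\lambda,\qquad
\hat\psi=\psi+\delta\hat\mu-\ell\hat\lambda.
$$
The triple $(u,\hat\varphi,\hat\psi)$ defines a map
$g:M\times\Delta^1\to\CF$. We have
$$
\delta\hat\varphi=\delta\varphi,\qquad
\delta\hat\psi+\ell\hat\varphi=\delta\psi+\ell\varphi,
$$
so both $f\circ g$ and $\pi\circ g$ factor through the projection to $M$.
There are no nonzero cochains of degree $d+1$ on $M$. Hence $g^*f^*\Xi$,
$g^*\pi^*\Xi_0$ and $\omega\varphi$ all vanish on $M\times\Delta^1$.
Pulling back \eqref{universal} by $g$ now gives
$$
\delta g^*\Omega=\omega\hat\varphi=\omega\,\delta\hat\lambda
=\delta(\omega\hat\lambda).
$$
Thus $g^*\Omega-\omega\hat\lambda$ is a cocycle. It takes the same value on
the fundamental cycles of the two ends of $M\times\Delta^1$, and this is
the required identity.
\end{proof}

\subsection{The quantum circuit}

We regard a chain or a cochain on $M$ as a function on $T$ with values in a
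finite alphabet, by storing at $v$ its values on the simplices based at
$v$.

\begin{proposition}\label{circuit}
There is a local quantum circuit with input $u\in C^1(M;G)$ and output
$(\alpha,\beta)$ such that, whenever $u$ is a cocycle, the output satisfies
\eqref{division} with probability one.
\end{proposition}

\begin{proof}
Each gate below depends on $u$ only within a bounded ball. If the
restriction of $u$ to that ball is not a cocycle, we let the gate be the
identity. From now on $u$ is a cocycle.

For $s\in K$ put $\mathbf e(s)=\exp(2\pi i\tr(s)/p)$. Give every edge and
every triangle of $M$ a register with basis $K$, so that the basis states
are the pairs $(\varphi,\psi)$. Put each register in the uniform
superposition. Next, multiply the state $(\varphi,\psi)$ by
$\mathbf e(\CI(u,\varphi,\psi))$; this takes one diagonal gate for each
$d$-simplex. Then apply to each register the Fourier transform with matrix
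$\bigl(p^{-1}\mathbf e(-st)\bigr)_{s,t\in K}$.

Regard the resulting basis states as pairs of chains $a\in C_1(M)$ and
$a'\in C_2(M)$. The amplitude of $(a,a')$ is proportional to
$$
\sum_{\varphi,\psi}\mathbf e\bigl(\CI(u,\varphi,\psi)
-\langle\varphi,a\rangle-\langle\psi,a'\rangle\bigr).
$$
This sum is unchanged when $(\varphi,\psi)$ is replaced by
$(\varphi+\delta\lambda,\psi+\delta\mu-\ell\lambda)$. On the other hand, by
Proposition~\ref{phase}, the replacement multiplies every term by
$$
\mathbf e\bigl(\langle\omega\lambda,[M]\rangle-\langle\delta\lambda,a\rangle
-\langle\delta\mu,a'\rangle+\langle\ell\lambda,a'\rangle\bigr).
$$
If the amplitude is nonzero, this factor equals $1$ for all $\lambda$ and
$\mu$. The argument of $\mathbf e$ is $K$-linear in $(\lambda,\mu)$, and
$\mathbf e$ is a nontrivial character, so the argument vanishes
identically. In other words, every basis state that occurs satisfies
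\begin{equation}\label{chains}
\bd a'=0,\qquad\bd a=[M]\cap\omega+a'\cap\ell.
\end{equation}

By Lemma~\ref{convert} in Section~4, a solution $(\alpha,\beta)$ of
\eqref{division} can be computed from $(u,a,a')$ by a rule of bounded
radius. We add its values into fresh registers by reversible gates, one for
each site. These gates commute, because they do not change $a$ or $a'$ and
they write to different registers. Measuring the fresh registers gives the
output.
\end{proof}

\subsection{The classical obstruction}

We now define the inputs $u^\theta$ and show that they have no local family
of solutions. For earlier uses of cohomology to rule out classical
strategies, see~\cite{ABKLM,ORBR}.

Let $\sigma=\{s\in\R^d:N\ge s_1\ge\dots\ge s_d\ge0\}$. This large simplex
and all its faces are subcomplexes of our triangulation, and $\sigma$
embeds in $M$. Its barycentric coordinates, scaled to have sum $N$, are
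$$
t_0=N-s_1,\qquad t_i=s_i-s_{i+1}\quad(0<i<d),\qquad t_d=s_d.
$$
Represent each site $v$ by a point of $[-N,2N)^d$, and let its
\emph{colour} $\kappa(v)$ be the least $i$ for which $t_i(v)$ is maximal.

\begin{claim}\label{colours}
If $v\in\sigma$ is a site with $t_i(v)=0$, then no site within distance $L$
of $v$ has colour $i$.
\end{claim}

\begin{proof}
The ball of radius $L$ about $v$ lies in $[-N,2N)^d$. On this ball
$t_i\le2L$, while the largest coordinate is at least $N/(d+1)=3L$.
\end{proof}

\begin{notation}\label{inputs}
Let $W=\{(i,j,k):0\le i<j\le d,\ k\in\{1,2\}\}$. For
$\theta\in\Gamma=(K^*)^W$ define $u^\theta\in C^1(M;G)$ as follows. On an
edge from a site of colour $i$ to a site of colour $j>i$, its value is
$(\tr\theta_{i,j,1},\tr\theta_{i,j,2})$. On an edge from colour $j$ to
colour $i<j$, its value is the negative of this. On an edge whose ends have
the same colour, its value is $0$.

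For $w=(i,j,k)$, let $U_w$ be the set of sites at which some edge with end
colours $\{i,j\}$ is based.
\end{notation}

The trace maps $K^*$ onto $\F_p$; fix a right inverse $\iota:\F_p\to K^*$.
For $g=(g_0,\dots,g_d)\in G^{d+1}$, let $\theta(g)_{i,j,k}$ be the image
under $\iota$ of the $k$th coordinate of $g_j-g_i$. Then $u^{\theta(g)}$ is
the coboundary of the function $v\mapsto g_{\kappa(v)}$.

\begin{proposition}\label{nolocal}
There is no family $(\alpha^\theta,\beta^\theta)_{\theta\in\Gamma}$ such
that:
\begin{enumerate}
\item for every $g\in G^{d+1}$, the pair with index $\theta(g)$ satisfies
\eqref{division} for $u^{\theta(g)}$; and
\item the values of $\alpha^\theta$ and $\beta^\theta$ on simplices based
at $v$ depend only on the $\theta_w$ with $\dist(v,U_w)<L$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a simplex $\tau$ of the triangulation of $\sigma$, let $\supp(\tau)$ be
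the set of those $i$ for which $t_i$ does not vanish identically on $\tau$.
Take a copy $\sigma\times\{g\}$ of $\sigma$ for each $g\in G^{d+1}$, and
identify $(\tau,g)$ with $(\tau,g')$ whenever $g$ and $g'$ agree on
$\supp(\tau)$. The result $\tilde X$ is a subdivision of the join of $d+1$
copies of the discrete set $G$, and so it is
$(d-1)$-connected~\cite{Mil}. The group $G$ acts freely on $\tilde X$ by
adding the same element to every $g_i$. Put $X=\tilde X/G$.

Since $\kappa(v)\in\supp(v)$, the function $(v,g)\mapsto g_{\kappa(v)}$ is
well defined on the vertices of $\tilde X$. It is $G$-equivariant, so its
coboundary descends to a cocycle $u\in Z^1(X;G)$. The pullback of $u$ to
$\sigma\times\{g\}$ is the restriction of $u^{\theta(g)}$. The sum of $u$
along a loop is the corresponding deck transformation, so the map $X\to BG$
given by $u$ is an isomorphism on fundamental groups. As $\pi_j(X)=0$ for
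$2\le j<d$, this map is $d$-connected. Therefore
\begin{equation}\label{connected}
\begin{gathered}
H^{d-2}(BG)\to H^{d-2}(X)\text{ is bijective, and}\\
H^d(BG)\to H^d(X)\text{ is injective.}
\end{gathered}
\end{equation}

Suppose that a family as in the statement exists. Let $\tau\subseteq\sigma$
be based at $v$, and let $i\notin\supp(\tau)$. Then $t_i(v)=0$. If $i$ is
one of the two colours of $w$, every site of $U_w$ is within distance $1$
of a site of colour $i$, so $\dist(v,U_w)\ge L$ by Claim~\ref{colours}. By
(2), the values of $\alpha^{\theta(g)}$ and $\beta^{\theta(g)}$ on $\tau$
therefore depend only on the differences $g_j-g_{j'}$ with
$j,j'\in\supp(\tau)$.

This means that these cochains fit together to give cochains $\alpha$ and
$\beta$ on $X$. Every simplex of $X$ comes from some $\sigma\times\{g\}$,
so by (1) the equations \eqref{division} hold on $X$. Hence $\omega$ is a
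multiple of $\ell$ in $H^*(X)$. By \eqref{connected} the same is true in
$H^*(BG)$, which contradicts Lemma~\ref{steenrod}(1).
\end{proof}

\subsection{Proof of Lemma~\ref{technical}}

\begin{proof}
Let $\Sigma$ be the set of $G$-valued functions on the edges based at the
origin. Let $V$ be the space of $K$-valued functions on the simplices of
dimensions $d-1$ and $d-2$ based at the origin. Then $\Sigma^T=C^1(M;G)$,
and the elements $y\in V^T$ are the pairs $(\alpha,\beta)$. By the
\emph{equations at $v$} we mean the equations \eqref{division} evaluated on
the simplices based at $v$. They are affine in $y$, and they involve $u$
and $y$ only on $v+Q_1$.

Take the circuit of Proposition~\ref{circuit}. By Fact~\ref{cone}(1) there
is a constant $r\ge1$ such that the law of $y\restriction(v+Q_1)$ depends
only on $u\restriction(v+Q_r)$. We may assume that all gates have radius at
most $r$. If $\bar u\in\Sigma^{Q_r}$ is the restriction of a coboundary,
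let $A(\bar u)$ be the affine subspace defined by the equations at the
origin. Otherwise let $A(\bar u)=V^{Q_r}$. For large $L$ it makes no
difference whether we mean coboundaries on $\R^d$ or on $M$, so these data
do not depend on $L$.

Let $u\in\Sigma^T$ and $v\in T$. If $u$ agrees with a coboundary on
$v+Q_r$, then by Proposition~\ref{circuit} and the choice of $r$ the
equations at $v$ hold with probability one. If it does not, there is no
condition at $v$. This proves (1).

Take $W$, $U_w$ and $u^\theta$ from Notation~\ref{inputs}. Then (2) holds
by construction. Finally, each $u^{\theta(g)}$ is a coboundary, so its
solutions are exactly the pairs that satisfy \eqref{division}. Hence (3)
follows from Proposition~\ref{nolocal}.
\end{proof}

\section{Poincar\'e duality by local rules}

Here we supply the step that was left open in the proof of
Proposition~\ref{circuit}: passing from the chain equations \eqref{chains}
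to the cochain equations \eqref{division}.

\subsection{A local inverse for the cap product}

Put $\Theta\eta=[M]\cap\eta$, and let $\delta'$ be $(-1)^{j+1}\delta$ on
cochains of degree $j$. By \eqref{cap} we have $\bd\Theta=\Theta\delta'$.
Since $d$ is even, $\delta'=\delta$ in degree $d-1$. We call a linear map
between spaces of chains or cochains of $M$ \emph{local} if its value on a
simplex depends only on the values of its argument within distance $O(1)$
of that simplex. The next lemma is a standard form of Poincar\'e duality.

\begin{lemma}\label{duality}
There are local linear maps
\begin{gather*}
J:C_j(M)\to C^{d-j}(M),\\
H:C_j(M)\to C_{j+1}(M),\qquad H':C^j(M)\to C^{j-1}(M)
\end{gather*}
such that
$$
J\bd=\delta'J,\qquad\Theta J-1=\bd H+H\bd,\qquad
1-J\Theta=\delta'H'+H'\delta'.
$$
\end{lemma}

\begin{proof}
On the triangulated $\R^d$, the cap product with the locally finite
fundamental cycle maps finitely supported cochains to finite chains. It
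induces an isomorphism on homology by Poincar\'e duality
\cite[Theorem~3.35]{Hat}. It commutes with translations, and its source and
target are bounded complexes of finitely generated free modules over the
group ring $K[\Z^d]$. So it is a chain homotopy equivalence over this ring.

Fix a homotopy inverse and the two homotopies. They are finite matrices
over $K[\Z^d]$, so they move supports by a bounded distance, and they were
chosen without reference to $L$. Tensoring over $K[\Z^d]$ with $K[T]$ gives
the required maps on $M$.
\end{proof}

\subsection{From chains to cochains}

\begin{lemma}\label{convert}
Let $u\in Z^1(M;G)$, and let $(a,a')$ satisfy \eqref{chains}. Then
$$
\beta=Ja',\qquad
\alpha=J\bigl(a+(Ha')\cap\ell\bigr)+H'(\omega+\beta\ell)
$$
satisfy \eqref{division}. Their values on simplices based at $v$ depend
only on the restrictions of $u$, $a$ and $a'$ to a ball of radius $O(1)$
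about $v$.
\end{lemma}

\begin{proof}
The last statement holds because $J$, $H$, $H'$ and the cup and cap
products are local. Since $\bd a'=0$, Lemma~\ref{duality} gives
$\delta\beta=0$ and $\Theta\beta=a'+\bd Ha'$. Put $\eta=\omega+\beta\ell$.
Using \eqref{cap} and \eqref{chains}, we find
\begin{align*}
\Theta\eta&=[M]\cap\omega+(\Theta\beta)\cap\ell\\
&=[M]\cap\omega+a'\cap\ell+(\bd Ha')\cap\ell
=\bd\bigl(a+(Ha')\cap\ell\bigr).
\end{align*}
The cochain $\eta$ has degree $d$, so $\delta'\eta=0$. Therefore
$$
\eta=J\Theta\eta+\delta H'\eta
=\delta J\bigl(a+(Ha')\cap\ell\bigr)+\delta H'\eta=\delta\alpha,
$$
as required.
\end{proof}

\end{document}
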